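\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theo}{Theorem}

\begin{document}

\title{Hyperfinite subfactors and meander algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.} A number $\delta^2>4$ is shown to be the index of an irreducible hyperfinite subfactor exactly when the meander algebra of loop weight $\delta$ is Connes embeddable. The subfactor can then be chosen with Temperley-Lieb standard invariant. It follows that the set of indices of irreducible hyperfinite subfactors is closed.

\section*{Introduction}

Let $R$ be the hyperfinite $II_1$ factor and let $\mathcal C(R)$ be the set of finite indices of its irreducible subfactors. In \cite{jo} Jones determines the part of $\mathcal C(R)$ lying in $[1,4]$ and asks for the rest.

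Without hyperfiniteness every index $>4$ occurs, with Temperley-Lieb standard invariant (Popa \cite{p93}). For $R$ the examples in the literature come mostly from commuting squares, see \cite{sc}, \cite{bi}, \cite{bc}. Popa conjectures in \cite{p23} that $\mathcal C(R)$ is contained in the set $\mathbb E^2$ of squared norms of bipartite graphs.

Bisch and C\'aceres conjecture in \cite{bc} that each index $>4$ of an irreducible finite depth subfactor, and possibly each element $>4$ of $\mathcal C(R)$, is the index of a hyperfinite subfactor with Temperley-Lieb invariant. They prove this up to $5$ and at $3+\sqrt5$. Kitamura obtains the integers $\geq6$ in \cite{ki}.

Two noncrossing pairings $\pi,\sigma$ of $n$ points, drawn on opposite sides of a line, form a system of meanders (\cite{dgg}). Let $|\pi\vee\sigma|$ be its number of loops. For $\delta>2$ the meander algebra $\M_\delta$ is the tracial von Neumann algebra generated by selfadjoint elements $s_{ij}$, $i,j\in\mathbb N$, with
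$$\tau(s_{i_1j_1}\ldots s_{i_nj_n})=\sum_{\pi,\sigma}\delta^{|\pi\vee\sigma|}$$
where $\pi$ joins only equal indices $i$ and $\sigma$ joins only equal indices $j$. It is a variant of the symmetric enveloping algebra studied in \cite{cjs}.

We prove that for every $\delta>2$ the following three properties are equivalent: $\delta^2$ belongs to $\mathcal C(R)$; the algebra $\M_\delta$ is Connes embeddable; there is a hyperfinite subfactor of index $\delta^2$ with Temperley-Lieb invariant. This establishes the conjecture of Bisch and C\'aceres in its strong form. Since the moments above are polynomials in $\delta$, it also shows that $\mathcal C(R)$ is closed.

We do not decide Popa's conjecture. Our results leave Jones' question open only for $\delta^2\in(4,2+\sqrt5)\setminus\mathbb E^2$, and there they identify it with the embedding problem for $\M_\delta$.

The main step (\S3 -- \S5) is the construction of a biunitary connection between two independent copies of a Temperley-Lieb bimodule. We minimize the failure of biunitarity and study the second variation. The closest earlier argument is that of C\'aceres \cite{ca}, who combines a second variation with the symmetric enveloping algebra to find projections with scalar expectation. Our test vectors are suggested by the work of Bourguignon and Lawson on stable Yang-Mills fields \cite{bl}, and they lead to a positive commutator estimate in the spirit of Mourre \cite{mo}. The subfactor is then found by a Baire argument (\S6), similar to the proof that $R$ is enforceable among embeddable factors \cite{go}. Consequences, including one for the Fuss-Catalan invariants of \cite{bj} and \cite{ba}, are in \S7.

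\section{Preliminaries}

Write $\delta=q+t$ with $0<q<1$ and $t=q^{-1}$. The constants $C$, and those implied by $O(\cdot)$, depend only on $\delta$.

A tracial von Neumann algebra is called embeddable if it embeds, with its trace, in an ultraproduct of matrix algebras. The factors $R$ and $L(F_\infty)$ are embeddable. The property passes to tensor products. It also passes to bounded selfadjoint families which are limits in moments of embeddable families.

Let $(B,\tau)$ be a tracial von Neumann algebra with finite dimensional center. Our bimodules are Hilbert $B$-bimodules, finitely generated on both sides, and algebraic operations are applied to bounded vectors. Relative tensor products are written $XY$ and $\xi\eta$. The projection of $\xi$ on the space of central vectors is denoted $\xi^\natural$. By the mean ergodic theorem $\xi^\natural$ is a limit of convex combinations of vectors $v^*\xi v$ with $v\in B$ unitary, and the same combinations work for any finite set of vectors. We refer to this as averaging over $v$.

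A bimodule $X$ is real if it has an antiunitary involution with $(a\xi b)^*=b^*\xi^*a^*$. There is then a unique bimodule map $\ev:XX\to B$ such that $\Tr=\tau\circ\ev$ satisfies
$$\Tr(\eta^*\xi)=\la\xi,\eta\ra=\Tr(\xi\eta^*).$$
If $X,Y$ are real, $\eta\xi\in YX$ acts from $X$ to $Y$ by $\xi'\mapsto\eta\ev(\xi\xi')$. This identifies the bounded vectors of $YX$ with $Hom(X_B,Y_B)$, and $\|w\|_2^2=\Tr(w^*w)$. The identity of $X$ is the central vector $\cap=\sum\xi_l\xi_l^*$, where $\{\xi_l\}$ is a right basis.

We call $X$ a $\delta$-bimodule if it is real and $\ev(\cap)=\delta1$. Temperley-Lieb diagrams then act between the powers of $X$. In particular each noncrossing pairing is a central vector of some $X^n$, and $\la\pi,\sigma\ra=\delta^{|\pi\vee\sigma|}$.

We call $X$ minimal if moreover $B$ is a $II_1$ factor and the pairings span the central vectors of every $X^n$. By Frobenius reciprocity $B\subset End(X_B)$ is then a subfactor of index $\delta^2$ with Temperley-Lieb invariant. The Jones-Wenzl projections $p_n$ cut out inequivalent irreducible real bimodules $X_n\subset X^n$, of dimension $d_n=(t^{n+1}-q^{n+1})/(t-q)$.

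The maps $p_{n+1}$ and $\sqrt{d_{n-1}/d_n}\,\ev\otimes1$ identify $XX_n$ with $X_{n+1}\oplus X_{n-1}$. Let $\xi^+,\xi^-$ be the two components of $a\mapsto\xi a$. On $X_{n+1}$ we have
\begin{equation}\label{adj}
(\xi^+)^*=\sqrt{d_{n+1}/d_n}\,(\xi^*)^-.
\end{equation}
We will need the following estimate of Vaes and Vergnioux (\cite{vv}, lemma A.4), which is uniform in $k$:
\begin{equation}\label{jw}
\|(p_{n+1}\otimes1_k)(1\otimes p_{n+k})-p_{n+k+1}\|\leq Cq^n.
\end{equation}

We now recall the free minimal bimodule (cf. \cite{su}, \cite{gjs}). Let $(P,\varphi)$ be generated by free generalized circular elements $c_i$ with $\varphi(c_ic_i^*)=t^{1/2}$ and $\varphi(c_i^*c_i)=q^{1/2}$. The state $\varphi$ is faithful (\cite{sh}). Let diagrams act on the powers of $\C^2$, with
$$\cap=t^{1/2}e_1\otimes e_2+q^{1/2}e_2\otimes e_1$$
and with $\ev$ the transposed form. The sum of the spaces $(\C^2)^{\otimes n}\otimes P$ is a graded $*$-algebra, with $e_1^*=e_2$. Set $x_i=(c_i,c_i^*)$ and let $A_n$ be the span of the elements $T(x_{i_1}\ldots x_{i_m})$, where $T$ is a diagram from $m$ to $n$ points.

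By the Wick formula, $\varphi(x_{i_1}\ldots x_{i_m})$ is the sum of the pairings which join equal indices. Numbers of loops are invariant under rotation, so $\varphi$ is a trace on $B=A_0''$ and $\varphi\ev(\xi\eta)=\varphi\ev(\eta\xi)$ on $A_1$. By freeness $L^{-1}\sum_{i\leq L}x_ix_i\to\cap$ in norm. Thus the completion $V$ of $A_1$ is a $\delta$-bimodule, and the bounded vectors of $V^n$ form the weak closure of $A_n$.

This bimodule is minimal. Indeed, for $\xi\in A_n$ choose an index $i$ not occurring in $\xi$. The free Poisson element $\ev(x_ix_i)$ has no atoms, so some function $v$ of it is a Haar unitary. By freeness the Ces\`aro means of $v^k\xi v^{-k}$ tend to $\varphi(\xi)$, which is a combination of pairings.

For bounded $\xi,\eta\in V^n$ put $[\xi,\eta]=\sum_\alpha\xi_\alpha\otimes\eta_\alpha\in P\otimes P$, the sum being over the $2^n$ coordinates. Then
\begin{equation}\label{br}
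[\xi,\eta][\xi',\eta']=[\xi\xi',\eta\eta'],\quad[\xi,\eta]^*=[\xi^*,\eta^*],\quad[T\xi,\eta]=[\xi,T^*\eta]
\end{equation}
for diagrams $T$. The elements
$$s_{ij}=[x_i,x_j]=c_i\otimes c_j+c_i^*\otimes c_j^*$$
have the moments given in the introduction, so they generate $\M_\delta$. Every bracket belongs to $\M_\delta$. To see this, write a diagram as $S_2^*S_1$, where $S_1,S_2$ only insert copies of $\cap$, and approximate each $\cap$ by $L^{-1}\sum x_ix_i$. In particular $B\otimes1\subset\M_\delta$.

\section{Matrix models}

Matrix models for loop weights which are norms of graphs are constructed in \cite{gjs}, \cite{gjsz}. The edges can be replaced by hyperfinite subfactors.

\begin{theo}
Let $(a_{xy})$ be a finite irreducible symmetric matrix with zero diagonal and norm $\delta>2$. If its nonzero entries are square roots of indices of extremal hyperfinite subfactors, then $\M_\delta$ is embeddable.
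\end{theo}

\begin{proof}
Let $\nu$ be the unit Perron-Frobenius vector and let $B=\bigoplus R_x$, with $R_x=R$ and $\tau(1_x)=\nu_x^2$. All amplifications of $R$ are isomorphic. So the subfactors give $R_x$-$R_y$ bimodules $X_{xy}=\overline{X_{yx}}$ of left dimension $a_{xy}\nu_y/\nu_x$ and right dimension $a_{xy}\nu_x/\nu_y$. Their sum $X$ is real, and it is a $\delta$-bimodule because
$$\tau(1_x\ev(\cap))=\sum_ya_{xy}\nu_x\nu_y=\delta\tau(1_x).$$

(I) Let $\{\xi_l\}$ be a right basis, so that $\{\xi_l^*\}$ is a left basis. The left and right traces on the bimodule endomorphisms of $X_{xy}$ both have mass $a_{xy}\nu_x\nu_y$, so by extremality they coincide. This means that $(\sum\xi_l^*\xi_l)^\natural=\cap$.

Replace the basis by a family $\{\sqrt{\lambda_v}\,\xi_lv\}$, where the $\lambda_v$ are averaging weights, and take real and imaginary parts. We obtain finite families of selfadjoint vectors, still denoted $\{\xi_l\}$, such that $\kappa=\sum\xi_l\xi_l$ tends to $\cap$ in $\|\cdot\|_2$ and stays bounded as an operator. The maps $\zeta\mapsto\sum\xi_l\zeta\xi_l$ are bounded by $\|\kappa\|^{1/2}\|\ev(\kappa)\|^{1/2}$, for both the Hilbert and the operator norms. By induction on a noncrossing pairing $\pi$ we get
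$$\sum_{l:\pi}\xi_{l_1}\ldots\xi_{l_n}\longrightarrow\pi$$
where the sum is over the multi-indices $l$ which are constant on the strings of $\pi$.

(II) Fix one such family. Embed $(B,\tau)$ in $R$, and let $M_k$ run over an increasing sequence of matrix algebras generating $R$. The maps
$$\Phi_{ll'}(a)=E_{M_k}\ev(\xi_lE_B(a)\xi_{l'})\hskip1cm(a\in M_k)$$
form a completely positive matrix, so $\Phi_{ll'}(a)=\sum_mz_{lm}^*az_{l'm}$ for some $z_{lm}\in M_k$. Since $\tau(\Phi_{ll'}(a)b)=\tau(a\Phi_{l'l}(b))$, we also have $\Phi_{ll'}(a)=\sum_mz_{lm}az_{l'm}^*$. The mean of these two expressions is $\sum_my_{lm}ay_{l'm}$, where the $y$'s are the real and imaginary parts of the $z$'s. Evaluating innermost strings first, we get for $k\to\infty$
$$\sum_{m:\sigma}\tau(y_{l_1m_1}\ldots y_{l_nm_n})\longrightarrow\la\xi_{l_1}\ldots\xi_{l_n},\sigma\ra.$$

Let $\{g_{il}\}$ and $\{g'_{jm}\}$ be free semicircular families. By (I), (II) and the Wick formula, the elements
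$$\sum_{l,m}y_{lm}\otimes g_{il}\otimes g'_{jm}\in M_k\otimes L(F_\infty)\otimes L(F_\infty)$$
approximate the $s_{ij}$ in moments.
\end{proof}

\section{The second variation}

Let $V$ be a minimal $\delta$-bimodule over $B$ and let $\U$ be a free ultrafilter on $\mathbb N$. Consider the tracial ultrapowers
$$N=(R\otimes B\otimes B)^\U,\hskip6mm K_{mn}=(R\otimes V_m\otimes V_n)^\U,\hskip6mm X=K_{10},\hskip6mm Y=K_{01}.$$
The $N$-bimodules $K_{mn}$ have dimension $d_{mn}=d_md_n$, and they are irreducible and inequivalent. Indeed, this is a statement about central vectors, and it passes to ultrapowers because $\|\xi-\xi^\natural\|\leq\sup_v\|\xi-v^*\xi v\|$.

We have $XY=YX=K_{11}$. So if $w\in YX=Hom(X_N,Y_N)$, its adjoint $w^*\in XY$ can be regarded again as an operator from $X$ to $Y$. We denote this operator by $w^\#$. The map $\#$ is an antiunitary involution, and $(awb)^\#=b^*w^\#a^*$ for $a,b\in N$. A unitary $w$ with $w^\#=w$ will be called a connection. This is a real form of Ocneanu's biunitarity.

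Unitaries $X\to Y$ exist, the dimensions being equal, and they lift to sequences of unitaries. Thus there is a unitary $u$ minimizing $\|u-u^\#\|_2$. We prove in \S5 that it is a connection.

The flip $\theta$ of the two copies of $(B,V)$ exchanges $X$ and $Y$, and $\theta u^*\theta$ is also a minimizer. Using $M_2\otimes R\simeq R$, replace $u$ by $u\oplus\theta u^*\theta$ and compose $\theta$ with the exchange of the two summands. We get a minimizer with $\theta u^*\theta=u$. It will be fixed until the end of \S5. Set
$$\Omega=u^\#u^*\in End(Y_N).$$

We turn these operators into $2\times2$ matrices. Let $K$ be the Hilbert sum of the $K_{mn}$ with $m-n$ even. The summand $K_{mn}$ is said to have height $\min(m,n)$ and degree $m-n$. Let $\gamma$ act on it by $(-1)^{(m-n)/2}$. For $m-n$ odd we identify
$$XK_{mn}=K_{m-1,n}\oplus K_{m+1,n},\hskip1cm YK_{mn}=K_{m,n+1}\oplus K_{m,n-1}$$
in this order, as in \S1, except that \emph{the second identification is multiplied by $\gamma$}.

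A right linear operator $w$ between two of the modules $X,Y$ now gives a matrix $\bigoplus w\otimes1=(w_{ij})$ acting on $\C^2\otimes K$, extended by zero on the missing summands of height $0$. This respects products and adjoints. At positive heights $u$ and $u^*$ are isometric, and $N$ acts diagonally by left multiplication. The entry $w_{ij}$ raises the degree by $2(i-j)$.

We write $\simeq$ for equality up to $O(q^h)$ in norm on the vectors of height $\geq h$, uniformly for bounded $w$ and $A$. For $w:X\to Y$ we have
\begin{equation}\label{sharp}
w^\#\simeq\begin{pmatrix}w_{22}^*&-tw_{21}^*\\-qw_{12}^*&w_{11}^*\end{pmatrix}.
\end{equation}
Indeed, let $w^{\alpha\beta}:K_{mn}\to K_{m+\alpha,n+\beta}$, with $\alpha,\beta=\pm1$, be the components of left multiplication by the vector $w\in K_{11}$. Formula (\ref{adj}) gives
$$w\simeq\gamma\begin{pmatrix}q^{1/2}w^{++}&t^{1/2}w^{-+}\\q^{1/2}w^{+-}&t^{1/2}w^{--}\end{pmatrix},\hskip8mm(w^{\alpha\beta})^*\simeq t^{(\alpha+\beta)/2}(w^\#)^{-\alpha,-\beta}$$
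and $\gamma$ commutes with the diagonal entries and anticommutes with the others. In particular $\|w^\#\|\leq C\|w\|$.

Let $E_X,E_Y$ be the trace preserving expectations $\delta^{-1}\ev$ from $End(X_N)$ and $End(Y_N)$ onto $N$. From $\ev(\xi^*\eta)=(\xi^+)^*\eta^++(\xi^-)^*\eta^-$ and (\ref{adj}) we get
\begin{equation}\label{exp}
\delta E_X(A)\simeq tA_{11}+qA_{22},\hskip1cm\delta E_Y(A)\simeq qA_{11}+tA_{22}.
\end{equation}
Finally, $\theta u^*\theta=u$ says that the symmetry $\vartheta=\gamma\theta$ of $K$ satisfies
\begin{equation}\label{flip}
\vartheta u_{11}\vartheta=u_{22}^*,\hskip1cm\vartheta u_{12}\vartheta=u_{12}^*,\hskip1cm\vartheta u_{21}\vartheta=u_{21}^*.
\end{equation}

We identify the conjugate of $\C^2\otimes K$ with $\C^2\otimes\bar K$ by $(f,g)\mapsto(\bar g,-\bar f)$. The conjugate of a matrix $A$ becomes
$$\check A=\begin{pmatrix}\bar A_{22}&-\bar A_{21}\\-\bar A_{12}&\bar A_{11}\end{pmatrix}.$$
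On $(\C^2\otimes K)\otimes(\C^2\otimes\bar K)$ let $\Sigma$ exchange the two copies of $\C^2$, and define
$$\mathcal Q(\Xi)=\la(\Omega\otimes1+1\otimes\check\Omega)\Xi,\Xi\ra-2\re\la\Sigma(1\otimes\check u^*)\Xi,(u^*\otimes1)\Xi\ra.$$

\begin{theo}
We have $\Omega=\Omega^*$. If $\Xi$ has height $\geq h$ in both factors, then $\mathcal Q(\Xi)\geq-Cq^h\|\Xi\|^2$.
\end{theo}

This is an operator inequality, so it also holds with $K$ replaced by a multiple of $K$ in either factor.

\begin{proof}
(I) The unitary $u$ maximizes $\re\la u,u^\#\ra$, and $\la w,w'^\#\ra$ is a symmetric bilinear form. Differentiate along $e^{isx}u$, with $x=x^*\in End(Y_N)$. The first derivative gives $\Omega=\Omega^*$. The second gives
$$\Tr(\Omega x^2)+\re\la xu,(xu)^\#\ra\geq0.$$
For an arbitrary $x$, apply this to $zx+\bar zx^*$ and integrate over $|z|=1$. We get
\begin{equation}\label{stab}
\la\Omega x,x\ra+\la x\Omega,x\ra+2\re\la xu,u^*x\ra\geq0
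\end{equation}
where the last scalar product is taken in $YX=XY$.

(II) Let $a,a',b,b'$ be bounded vectors of $K_\kappa,K_{\kappa'},K_\nu,K_{\nu'}$. Let $S,S'$ be morphisms from $K_\kappa K_\nu$ and $K_{\kappa'}K_{\nu'}$ to a common bimodule. By Frobenius reciprocity
$$\la S(avb^*),S'(a'vb'^*)\ra=\la T(v^*a'^*av),b'^*b\ra$$
where $T$ is a rotation of $S'^*S$. Averaging over $v$ replaces $a'^*a$ by its central part, and then $b'^*b$ can be replaced by its central part too. So the average is zero unless $\kappa=\kappa'$ and $\nu=\nu'$, in which case it is
$$\la a,a'\ra\la b',b\ra\Tr(S'^*S)/d_\kappa d_\nu.$$

For $U,U'\in\{X,Y\}$ define, on finite sums of tensors of bounded vectors,
$$\Theta_v:\bigoplus_\lambda UK_\lambda\otimes\overline{U'K_\lambda}\to UU',\hskip8mm a\otimes\bar b\mapsto d_\lambda^{1/2}(1\otimes\ev\otimes1)(avb^*).$$
On a summand $K_\kappa\otimes\bar K_\nu$ this has the form $S(avb^*)$, and a rotation of $S$ factors as $UK_\kappa\to K_\lambda\to U'K_\nu$. Thus different $\lambda$ give orthogonal morphisms $S$, and
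$$\Tr(S^*S)=d_\lambda\cdot\frac{d_\kappa}{d_\lambda}\cdot\frac{d_\nu}{d_\lambda}\cdot d_\lambda=d_\kappa d_\nu.$$
It follows that $\Theta_v$ preserves scalar products on average.

We must compare the maps $\Theta_v$ for $(Y,X)$ and $(X,Y)$. The summand $K_{m,n+\beta}\otimes\bar K_{m+\alpha,n}$ occurs once in each domain, at $\lambda=(m,n)$ and at $\lambda=(m+\alpha,n+\beta)$ respectively. With the identifications of \S1, the two morphisms $S$ are positive multiples of the same iterated evaluation. They have the same norm, so they are equal.

Read the signs $+,-$ as the indices $1,2$. In $\C^2\otimes\C^2$ our summand has position $(\beta,\alpha)$ in the first domain and $(\alpha,\beta)$ in the second. The factors $\gamma$ contribute the relative sign $-\alpha\beta$, and the map $(f,g)\mapsto(\bar g,-\bar f)$ contributes $\alpha\beta$. So the two maps $\Theta_v$ differ by $-\Sigma$.

Now let $\Xi\in\bigoplus YK_\lambda\otimes\overline{YK_\lambda}$ and $x=\Theta_v(\Xi)$. The elements $\Omega x$, $x\Omega$, $xu$, $u^*x$ are the images under $\Theta_v$ of
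$$(\Omega\otimes1)\Xi,\hskip6mm(1\otimes\check\Omega)\Xi,\hskip6mm(1\otimes\check u^*)\Xi,\hskip6mm(u^*\otimes1)\Xi.$$
Averaging (\ref{stab}) gives $\mathcal Q(\Xi)\geq0$. By density this holds on the Hilbert sum.

(III) On $\bigoplus_{\lambda,\mu}YK_\lambda\otimes\overline{YK_\mu}$ the form $\mathcal Q$ is block diagonal with respect to $\lambda-\mu$, so we may fix this difference. Write it as $\nu-\nu'$ with $\nu,\nu'\in\mathbb N^2$ of even degree: take the positive and negative parts, and add $(1,0)$ to both if needed. On the support of $\Xi$ the index $\lambda-\nu=\mu-\nu'$ has height $\geq h-2$.

By (\ref{jw}), the inclusions $K_{\kappa+\nu}\subset K_\kappa K_\nu$ are compatible up to $O(q^h)$ with the decompositions of \S1, uniformly in $\nu$. So they intertwine, up to $O(q^h)$, the matrices $\Omega$ and $u$ with $\Omega\otimes1$ and $\pm u\otimes1$. The constant sign comes from $\gamma$. If it is negative, we remove it by multiplying the inclusion of $K_{mn}$ by $(-1)^n$.

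As a left module $K_\nu$ embeds in a multiple of $L^2(N)$. Hence $KK_\nu$ embeds in a multiple of $K$, compatibly with $u$ and $\Omega$. Doing the same with $\nu'$ in the second factor brings us back to (II).
\end{proof}

\section{A positive commutator}

Test vectors for theorem 2 will be built from vectors almost fixed by $u$. These exist for an index reason. Consider the subspace
$$\K=\bigoplus_{n\geq0}XK_{n+1,n}=\bigoplus_{n\geq0}\,(K_{nn}\oplus K_{n+2,n})$$
of $\C^2\otimes K$. Its image under $u$ is $\bigoplus YK_{n+1,n}=\K\ominus K_{00}$. So $u$ is a right $N$-linear isometry of $\K$, with cokernel $K_{00}=L^2(N)$.

\begin{theo}
For arbitrarily large integers $H$ there is a unit vector $\phi=(f,g)\in\K$, supported at heights between $H$ and $4H$, such that
$$\|f\|^2\geq\frac14,\hskip8mm\|u\phi-\phi\|\leq H^{-3/4},\hskip8mm\la y\phi,\phi\ra\leq C^H\tau(y)\quad(y\in N_+).$$
\end{theo}

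\begin{proof}
Let $\mathbf h$ be the height operator on $\K$ and let $Z=diag(1,-1)$. Then
\begin{equation}\label{height}
u\mathbf h=(\mathbf h-Z)u.
\end{equation}

Let $\psi_0=1\in K_{00}$. The vectors $u^j\psi_0$ are orthonormal over $N$. For each $n$ the module $1_{\mathbf h\leq n}\K$ has finite $N$-dimension, so by Bessel's inequality $\sum_j\|1_{\mathbf h\leq n}u^j\psi_0\|^2<\infty$. Thus the map $a\mapsto1_{\mathbf h\leq n}\sum a_ju^j\psi_0$ is compact on $\ell^2$.

Let $\psi$ be the unit vector proportional to $\sum_{j\leq2L}\min(j,2L-j)u^j\psi_0$. It has height $\leq2L$, and $\|u\psi-\psi\|\leq C/L$. By (\ref{height}),
$$\sum_{i=1}^{8L}\la Zu^i\psi,u^i\psi\ra\geq-\la\mathbf h\psi,\psi\ra\geq-2L.$$
So one of the vectors $u^i\psi$, say $\psi_L=(f_L,g_L)$, has $\|f_L\|^2\geq3/8$. Its height is at most $10L$. Its coefficients tend weakly to $0$ as $L\to\infty$, so $1_{\mathbf h\leq n}\psi_L\to0$ for each $n$.

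Choose real functions $\chi_k$, $k\geq1$, supported in $[2^{k-1},2^{k+1}]$, with Lipschitz constants $O(2^{-k})$, with $|\chi_k|\leq1$ and with $\sum\chi_k^2=1$ on $[2,\infty)$. Write $\chi_k$ for $\chi_k(\mathbf h)$. By (\ref{height}) we have $\|[u,\chi_k]\|=O(2^{-k})$. Also $\chi_k\psi_L=0$ unless $2^{k-1}\leq10L$. Hence
$$\|(u-1)\chi_k\psi_L\|\leq C2^{-k}.$$

Fix $k_0>10$. For large $L$ we have
$$\sum_{k\geq k_0}\Big(\|\chi_kf_L\|^2-\frac14\|\chi_k\psi_L\|^2\Big)\geq\frac19>\sum_{k\geq k_0}k^{-2}$$
so some term on the left exceeds $k^{-2}$. For this $k$ put $H=2^{k-1}$ and $\phi=\chi_k\psi_L/\|\chi_k\psi_L\|$. Then $\|f\|^2\geq1/4$ and $\|u\phi-\phi\|\leq Ck2^{-k}$, which is at most $H^{-3/4}$ if $k_0$ is large. Finally $\|\phi y\|\leq k\|y\|_2$ for $y\in N$, so for $y\geq0$
$$\la y\phi,\phi\ra\leq k^2\dim_N(1_{\mathbf h\leq4H}\K)\,\tau(y)\leq C^H\tau(y).\qedhere$$
\end{proof}

For $\phi=(f,g)\in\C^2\otimes K$ define
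\begin{gather*}
D(\phi)=\frac12\sum_{k=1}^2\Big(\|(u-1)(e_k\otimes f)\|^2+\|(u-1)(e_k\otimes g)\|^2\Big),\\
J(\phi)=\|(u\phi)_1\|^2-\|f\|^2.
\end{gather*}
The first quantity is small when each $u_{ij}$ acts on $f$ and $g$ almost as $\delta_{ij}$. The second is the mass moved by $u$ into the first component.

\begin{theo}
There is a constant $c>0$ such that for every $\phi$ of height $\geq h$
$$cD(\phi)\leq J(\phi)+C\|u\phi-\phi\|^2+Cq^h\|\phi\|^2.$$
\end{theo}

\begin{proof}
We may assume $h\geq3$. For a matrix $A$ put
\begin{align*}
A_1&=\la A_{11}f,f\ra,&A_3&=\la A_{12}g,f\ra,&A_5&=\la A_{22}f,f\ra,\\
A_2&=\la A_{22}g,g\ra,&A_4&=\la A_{21}f,g\ra,&A_6&=\la A_{11}g,g\ra.
\end{align*}
With $\nu_k=\re(1-u)_k$ we have $D=\nu_1+\nu_2+\nu_5+\nu_6$. Let $r=2q/(1+q)$, so that
$$0<r<1,\hskip1cm r=q(2-r),\hskip1cm(2-r)^2\leq t.$$
Define
$$\ell(A)=4(A_1+A_2)+2(1+r)(A_3+A_4)+(A_1+A_5)+r^2(A_2+A_6)$$
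and $Q(\phi)=\ell(\Omega+1-u-u^*)$. We bound $Q$ from above by algebra, and from below by theorem 2.

(I) Put $e=u\phi-\phi$, $j=\re\la e,(f,0)\ra$ and $G=\Omega-1$. We write $\approx$ and $\lesssim$ for relations valid up to $O(\|e\|\sqrt D+q^h\|\phi\|^2)$. Note that $\|e\|\leq2\sqrt D$.

We have $2\re\la e,\phi\ra=-\|e\|^2$. Also the vectors $(u-1)(f,0)$ and $(u-1)(0,g)$ have sum $e$, and squared norms $2\nu_1$ and $2\nu_2$. Therefore
$$J\approx2j,\hskip6mm\nu_2\approx\nu_1,\hskip6mm\re u_3=\nu_1+j,\hskip6mm\re u_4\approx\nu_1-j.$$
This gives
$$\ell(2-u-u^*)\approx\big(2+2(2-r)^2\big)\nu_1+2\nu_5+2r^2\nu_6.$$

Since $G=G^*$, the remaining part of $Q$ is
$$\ell(G)=4\re(G_1+G_3)+4r\re(G_2+G_4)+(G_1+G_5)+(2-r)^2(G_2+q^2G_6).$$
From $G=u^\#(u^*-1)+(u^\#-1)$ and (\ref{sharp}), the vectors $G(e_k\otimes f)$ and $G(e_k\otimes g)$ have norm $O(\sqrt D+q^h\|\phi\|)$. Pair the identity $G\phi=(u^\#-1)\phi-e-Ge$ with $(f,0)$ and $(0,g)$. By (\ref{sharp}) we get
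\begin{align*}
\re(G_1+G_3)&\approx-\nu_5-t\re u_4-j\approx-\nu_5-t\nu_1+(t-1)j,\\
\re(G_2+G_4)&\approx-\nu_6-q\re u_3+j=-\nu_6-q\nu_1+(1-q)j.
\end{align*}

For $a=f$ or $a=g$, the formula $\Omega=u^\#u^*$ gives
\begin{align*}
\la\Omega_{11}a,a\ra&\approx\la u_{11}^*a,u_{22}a\ra-t\la u_{12}^*a,u_{21}a\ra,\\
\la\Omega_{22}a,a\ra&\approx\la u_{22}^*a,u_{11}a\ra-q\la u_{21}^*a,u_{12}a\ra.
\end{align*}
We apply $2|\la x,y\ra|\leq\|x\|^2+\|y\|^2$ and use that $u$ and $u^*$ are isometric. For $a=f$ this gives
$$G_1+G_5\lesssim\frac{t-1}2\big(\|u_{12}^*f\|^2+\|u_{21}f\|^2\big)\leq2(t-1)\nu_1.$$
For $a=g$ we write the off-diagonal terms of $q^2\Omega_{11}+\Omega_{22}$ as $\la qu_{12}^*g,u_{21}g\ra$ and $\la u_{21}^*g,qu_{12}g\ra$. We get $q^2\Omega_6+\Omega_2\lesssim(1+q^2)\|g\|^2$, that is, $G_2+q^2G_6\lesssim0$.

In the sum of these estimates $\nu_1$ has coefficient $2(2-r)^2-2t-4rq\leq-4rq$. So, with $c_0=2(t-1)+2r(1-q)>0$,
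\begin{equation}\label{upper}
Q(\phi)\lesssim-4rq\,\nu_1-2\nu_5-2r(2-r)\nu_6+c_0J.
\end{equation}
This holds in multiples of $K$ as well.

(II) For $\phi=(f,g)$ and $\phi'=(f',g')$, put $\eta_1=\bar g'$ and $\eta_2=-\bar f'$. Define $\Xi=\Xi(\phi,\phi')$ by its components along $\C^2\otimes\C^2$:
$$\Xi_{11}=2f\otimes\eta_1,\hskip6mm\Xi_{22}=2g\otimes\eta_2,\hskip6mm\Xi_{12}=\Xi_{21}=f\otimes\eta_2+rg\otimes\eta_1.$$
Since $\Sigma\Xi=\Xi$, the last scalar product in $\mathcal Q(\Xi)$ equals
\begin{equation}\label{cross}
\sum_{i,j,k,l}\la(u_{lk}\otimes(\check u_{jk})^*)\Xi_{ji},\Xi_{li}\ra.
\end{equation}

Take the vectors $(f,g)$ of theorem 3, and in two copies of $K$ form
$$\phi^H=(f\oplus\vartheta g,\;g\oplus\vartheta f).$$
Both components are unit vectors. By (\ref{flip}) we have $\|u\phi^H-\phi^H\|\to0$, and the coefficient $u_3$ of $\phi^H$ is real. Pass to a subsequence along which all coefficients converge, and let $\mu=\lim u_3$. As $\phi^H$ is almost fixed by $u$ and $u^*$, in the limit
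$$u_3=u_4=\mu,\hskip1cm u_1=u_2=1-\mu.$$
The first column of $u$ is isometric, so $\mu^2+(1-\mu)^2\leq1$. Thus $0\leq\mu\leq1$.

In each copy of $K$ the two components of $\phi^H$ are homogeneous, and the degree of the second exceeds that of the first by $2$. So for $A=1,u,\Omega$ all coefficients $\la A_{ij}\phi^H_k,\phi^H_l\ra$ other than $A_1,\ldots,A_6$ vanish. For $\Xi=\Xi(\phi^H,\phi^H)$ it follows that $\Omega\otimes1$ and $1\otimes\check\Omega$ each contribute $\ell(\Omega)$ to $\mathcal Q(\Xi)$, and that (\ref{cross}) is twice
$$4u_1u_2+2(u_1u_3+u_4u_5)+2r(u_2u_4+u_3u_6)+ru_3u_4+u_1u_5+r^2u_2u_6.$$
Put $\nu=\nu_5+r(2-r)\nu_6$ and substitute the limit values. Theorem 2 and (\ref{upper}) give
$$0\leq\frac12\lim\mathcal Q(\Xi)=\lim Q(\phi^H)-2(2-r)\mu^2+2\mu\nu\leq-4rq\mu-2(1-\mu)\nu.$$
Hence $\mu=\nu=0$, that is, $D(\phi^H)\to0$.

(III) Now let $\phi$ be any vector of height $\geq h$, and take $\Xi=\Xi(\phi,\phi^H)$. The vectors $\eta_1,\eta_2$ are orthonormal, so $\la(A\otimes1)\Xi,\Xi\ra=\ell(A)$ for every matrix $A$. By (II), the matrices $\check u^*$ and $\check\Omega$ act asymptotically as the identity on the vectors $e_k\otimes\eta_l$. Thus $\mathcal Q(\Xi)\to Q(\phi)$, and theorem 2 gives
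$$Q(\phi)\geq-Cq^h\|\phi\|^2.$$
Together with (\ref{upper}) and $\nu_2\approx\nu_1$, this gives $c_1D\lesssim c_0J$ for some $c_1>0$. The term $O(\|e\|\sqrt D)$ is at most $c_1D/2+C\|e\|^2$, and the result follows.
\end{proof}

\section{Existence of connections}

So far we know that $u$ and $u^\#$ almost agree on certain vectors. To pass to the trace we follow these vectors for a long time. An entropy estimate then produces a projection of $N$ which almost commutes with $u$.

\begin{theo}
The minimizer $u$ is a connection.
\end{theo}

\begin{proof}
Fix a large integer $\Lambda$. Take $\phi$ and $H$ as in theorem 3, and put
$$n=\Lambda H,\hskip6mm\varepsilon=H^{-3/4},\hskip6mm T=diag(1,1-\varepsilon)\,u,\hskip6mm\phi_j=T^j\phi=(f_j,g_j).$$
The symbol $o(1)$ refers to $H\to\infty$ with $\Lambda$ fixed.

(I) Since $T$ is a contraction, $\|T\phi_j-\phi_j\|\leq2\varepsilon$, so $\|u\phi_j-\phi_j\|\leq3\varepsilon$. By (\ref{height}) the operator
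$$(1-\varepsilon)^{\mathbf h}\,T\,(1-\varepsilon)^{-\mathbf h}=diag(1-\varepsilon,1)\,u$$
is a contraction too. So the part of $\phi_j$ of height $<H/2$ has norm at most $(1-\varepsilon)^{H/2}=O(\varepsilon^2)$. Theorem 4, applied to the other part, gives
$$cD(\phi_j)\leq\|f_{j+1}\|^2-\|f_j\|^2+C\varepsilon^2.$$
As $n\varepsilon^2\to0$, the sum $\sum_{j<n}D(\phi_j)$ is bounded, and $\|f_j\|^2\geq1/5$ for $j\leq n$ and large $H$. Also $\|\phi_j\|^2-\|\phi_{j+1}\|^2\geq\varepsilon\|g_{j+1}\|^2$, so $\sum_{j<n}\|g_j\|^2\leq1+\varepsilon^{-1}=o(n)$.

On the operators of $K$ consider the positive functional
$$\omega(x)=\frac1n\sum_{j<n}\la xf_j,f_j\ra.$$
We have $1/5\leq\omega(1)\leq1$. The bound on $\sum D(\phi_j)$ and the Cauchy-Schwarz inequality have the following consequence. If $A$ is a matrix and $W$ is one of $u,u^\#,\Omega$ or their adjoints, then
\begin{equation}\label{flat}
\omega((WA)_{ik})=\omega(A_{ik})+o(1)\|A\|=\omega((AW)_{ik})+o(1)\|A\|.
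\end{equation}
Moreover, (\ref{sharp}) and (\ref{exp}) may be used inside $\omega$ with error $o(1)$.

(II) The $f_j$ are bounded vectors, so $\omega$ has a density $\rho_0\in N_+$ on $N$. The maps
$$\Phi(y)=E_X(u^*yu),\hskip1cm\Phi'(y)=E_Y(uyu^*)$$
of $N$ are positive, unital, trace preserving and adjoint to each other. By (\ref{exp}) and (\ref{flat}), both move $\rho_0$ by $o(1)$ in $\|\cdot\|_1$. So the element
$$\rho=H^{-1}+\sum_{k\geq0}2^{-k-1}\Big(\frac{\Phi+\Phi'}2\Big)^k(\rho_0)$$
satisfies $\|\rho-\rho_0\|_1=o(1)$. It also satisfies $\Phi(\rho)\leq4\rho$ and $\Phi'(\rho)\leq4\rho$.

The Pimsner-Popa inequality $x\leq\delta^2E(x)$ for $x\geq0$ (\cite{pp}) gives $u^*\rho u\leq4\delta^2\rho$ and $u\rho u^*\leq4\delta^2\rho$. Put
$$d=\log(H\rho)\geq0,\hskip1cm v=u^*du-d.$$
The logarithm being operator monotone, we get $\|v\|\leq\log(4\delta^2)$.

(III) Since $d\geq0$ acts diagonally, we have
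$$\la d\phi_{j+1},\phi_{j+1}\ra\leq\la du\phi_j,u\phi_j\ra=\la d\phi_j,\phi_j\ra+\la v\phi_j,\phi_j\ra.$$
By Jensen's inequality and theorem 3, $\la d\phi,\phi\ra\leq\log\la H\rho\phi,\phi\ra\leq CH$. Summing over $j<n$ and using $\sum\|g_j\|^2=o(n)$, we obtain
$$\omega(v_{11})\geq-C/\Lambda-o(1).$$

Next let $w=du-ud=uv$. From $u^\#=\Omega u$ we get
$$w^\#=u^\#d-du^\#=-\Omega w+[\Omega,d]u.$$
This shows that the skew-adjoint operator $[\Omega,d]$ has norm $O(1)$. Apply $\re\omega$ to the $(1,1)$ entry of this identity. By (\ref{sharp}) and (\ref{flat}) the result is
$$\omega(v_{22})=-\omega(v_{11})+o(1).$$
Now (\ref{exp}) and $t>q$ give
$$\Tr(\rho v)=\delta\,\omega(E_X(v))+o(1)=(t-q)\,\omega(v_{11})+o(1)\geq-C/\Lambda-o(1).$$

(IV) The number $-\Tr(\rho v)$ is the relative entropy of $\rho$ with respect to $u^*\rho u$. Integrate the inequality $x\log(x/y)-x+y\geq(\sqrt x-\sqrt y)^2$ against the joint spectral measure of left multiplication by $\rho$ and right multiplication by $u^*\rho u$. This gives
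$$\|u\rho^{1/2}-\rho^{1/2}u\|_2^2\leq C/\Lambda+o(1).$$
By (\ref{exp}) and (\ref{flat}) we also have
$$\|(u-u^\#)\rho^{1/2}\|_2^2=\delta\,\omega(E_X(|u-u^\#|^2))+o(1)=o(1).$$

Connes' inequality (\cite{co}, \S1.2) states that for positive $a,b$
$$\int_0^\infty\|1_{(s,\infty)}(a^2)-1_{(s,\infty)}(b^2)\|_2^2\,ds\leq\|a-b\|_2\|a+b\|_2.$$
Apply it to $\rho^{1/2}$ and $u^*\rho^{1/2}u$, and recall that $\rho=\int1_{(s,\infty)}(\rho)\,ds$ has trace between $1/5$ and $2$. Given $\eta>0$, take $\Lambda$ and then $H$ large. We find a nonzero spectral projection $p\in N$ of $\rho$ with
$$\|up-pu\|_2^2+\|(u-u^\#)p\|_2^2\leq\eta\,\tau(p).$$

Normalize the trace of $pNp$. The contraction $pup:pXp\to pYp$ is within $O(\sqrt\eta)$ of a unitary in $\|\cdot\|_2$, and within $\sqrt\eta$ of $(pup)^\#=pu^\#p$. But $p$ is unitarily conjugate to a projection of the tensor factor $R$. So $(pNp,pXp,pYp,\#)$ is isomorphic to $(N,X,Y,\#)$. The minimality of $u$ gives $\|u-u^\#\|_2=O(\sqrt\eta)$, and $\eta$ is arbitrary.
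\end{proof}

\section{Hyperfinite subfactors}

\begin{theo}
For $\delta>2$ the following are equivalent.

(i) There is an irreducible subfactor of $R$ of index $\delta^2$.

(ii) There is an extremal subfactor of $R$ of index $\delta^2$.

(iii) The meander algebra $\M_\delta$ is embeddable.

(iv) There is a minimal $\delta$-bimodule over $R$.

(v) There is a subfactor of $R$ of index $\delta^2$ with Temperley-Lieb standard invariant.
\end{theo}

\begin{proof}
The implications (iv) $\Rightarrow$ (v) $\Rightarrow$ (i) $\Rightarrow$ (ii) are clear, and (ii) $\Rightarrow$ (iii) is theorem 1 for a $2\times2$ matrix. Assume (iii), and let $(B,V)$ be the free minimal bimodule of \S1.

(I) We first use the connection to move all of $B$ into an embeddable tensor factor. Represent the connection of theorem 5 by a bounded sequence $u_n=u_n^\#$ in $R\otimes V\otimes V$. For $b\in B$ and bounded $\xi\in V$ put
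\begin{align*}
\iota(b)&=1\otimes[b,1]\otimes1\ \in R\otimes\M_\delta\otimes B,\\
\iota_n(\xi)&=(id\otimes[\xi,\cdot\,]\otimes id)(u_n)\ \in R\otimes\M_\delta\otimes V.
\end{align*}
A bracket is a finite sum of tensor products of coordinates. So $[\xi,\cdot\,]$ is normal, completely bounded, and bounded for the Hilbert norms. By (\ref{br}) the maps $\iota_n$ are $B$-bimodular and commute with the involutions. They also satisfy
$$\ev(\iota_n(\xi)\iota_n(\xi'))=(id\otimes[\xi\xi',\cdot\,]\otimes id)(u_n^*u_n)$$
where $u_n^*u_n\in R\otimes VV\otimes B$ tends to $1\otimes\cap\otimes1$. Since $[\xi\xi',\cap]=[\ev(\xi\xi'),1]$, the right side tends to $\iota(\ev(\xi\xi'))$.

We thus have an embedding $\iota$ of $(B,V)$ in the ultrapower of the pair $(R\otimes\M_\delta\otimes B,\,R\otimes\M_\delta\otimes V)$. It preserves the trace, the products, the involutions and $\ev$, and it sends $B$ into $\M_\delta$.

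(II) Take countably many selfadjoint variables of two sorts, $b_i$ for the algebra and $\xi_i$ for the bimodule. Form terms of both sorts by using products, $\ev$ and linear combinations over $\mathbb Q[i]$. Assign to the variables values with $\|b_i\|\leq1$ and $\|\ev(\xi_i\xi_i)\|\leq1$. The law of the assignment is the list of traces of all algebra terms. It determines the scalar products between products of terms and pairings.

Let $\mathcal L$ be the pointwise closure of the laws of assignments in the pairs $(M_k\otimes B,M_k\otimes V)$, $k\geq1$. This is a compact metrizable space. Each of its points is realized in an ultraproduct of such pairs. Conversely, assignments in ultraproducts lift with the same bounds: for a bimodule variable, replace a selfadjoint lift $\xi$ by $a\xi a$ with $a=\min(1,\ev(\xi\xi)^{-1/2})$.

Fix a rational $\varepsilon>0$. We claim that each of the following conditions holds on a dense open subset of $\mathcal L$.

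\smallskip

(a) A given finite set $F$ of algebra terms lies within $\varepsilon$, in $\|\cdot\|_2$, of a finite dimensional subalgebra of the von Neumann algebra generated by all algebra terms.

(b) The vector $\cap$ lies within $\varepsilon$ of a sum of products of two bimodule terms.

(c) A given product of $n$ bimodule terms lies within $\varepsilon$ of the span of the pairings and of the commutators $a\zeta-\zeta a$. Here $a$ is an algebra term and $\zeta$ is a product of $n$ bimodule terms. For $n=0$ these products are replaced by algebra terms.

\smallskip

With strict inequalities, (b) and (c) are open. They are dense because $M_k\otimes V$ is minimal, so that the pairings and the commutators span a dense subspace of each of its powers. A basic neighborhood of a law involves only finitely many variables, and multiples of the required elements can be assigned to other variables.

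For (a), start with an assignment in $(M_k\otimes B,M_k\otimes V)$ and a basic neighborhood of its law. Put $S=M_k\otimes R\otimes\M_\delta$. Applying $id\otimes\iota$ and lifting, we get an assignment in $(S\otimes B,S\otimes V)$ whose law is in the neighborhood, and for which $F$ is within $\varepsilon/2$ of $S$.

By (iii) the algebra $S$ embeds in an ultraproduct of matrix algebras $M_l$. Hence $(S\otimes B,S\otimes V)$ embeds in the ultraproduct of the pairs $(M_l\otimes B,M_l\otimes V)$. Lifting again, we get an assignment in one of these pairs whose law is in the neighborhood, and for which $F$ is at distance $<\varepsilon$ from $M_l$. Assign the real and imaginary parts of the matrix units of $M_l$ to unused variables. In a tracial von Neumann algebra, approximate matrix units are close to exact ones, possibly with a smaller unit. So (a) holds in a neighborhood of the resulting law, and the claim is proved.

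(III) By Baire's theorem some law satisfies all these countably many conditions. Realize it in an ultraproduct $(\hat B,\hat V)$. Let $B_0\subset\hat B$ be the von Neumann algebra generated by the algebra terms, and let $V_0\subset\hat V$ be the closure of the bimodule terms. Then $V_0$ is a Hilbert $B_0$-bimodule, stable under the involution, whose inner products $\ev(\xi^*\eta)$ lie in $B_0$.

By (c) with $n=0$ the algebra $B_0$ is a factor, and by (a) it is approximately finite dimensional. By (b) the right $\hat B$-module generated by $V_0$ is $\hat V$. So an orthonormal right basis of $V_0$ over $B_0$ is also one of $\hat V$ over $\hat B$. Thus $V_0$ has dimension $\delta$, and it is a $\delta$-bimodule with the same vector $\cap$.

By (c) the pairings span the central vectors of each $V_0^n$. In particular $V_0$ has no nonzero central vector, so $B_0$ is not a matrix algebra. Hence $B_0\simeq R$ and $V_0$ is minimal.
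\end{proof}

\section{Indices and Fuss-Catalan subfactors}

\begin{theo}
The set $\mathcal C(R)$ is closed.
\end{theo}

\begin{proof}
Its intersection with $[1,4]$ is the closed set formed by $4$ and the numbers $4\cos^2(\pi/n)$, $n\geq3$ (\cite{jo}). Suppose that $\delta_n^2\in\mathcal C(R)$ and $\delta_n\to\delta>2$. By theorem 6 the algebras $\M_{\delta_n}$ are embeddable for large $n$. Their generators converge in moments to those of $\M_\delta$. So $\M_\delta$ is embeddable, and theorem 6 applies again.
\end{proof}

By theorems 1 and 6, $\mathcal C(R)$ contains the squared norm of any matrix as in theorem 1. Taking adjacency matrices and using theorem 7, we see that it contains $\mathbb E^2$. By Shearer's theorem \cite{she} the set $\mathbb E^2$ contains $[2+\sqrt5,\infty)$.

The Fuss-Catalan algebras of Bisch and Jones \cite{bj} are spanned by noncrossing pairings in two colors, with one loop weight for each color. In \cite{ba} Banica obtains them from quantum automorphism groups of finite dimensional inclusions. In the tracial case he realizes them by fixed point subfactors, using minimal actions on free product factors. For $R$ we have the following criterion.

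\begin{theo}
Let $\delta_1,\delta_2>2$. The Fuss-Catalan invariant with loop weights $\delta_1,\delta_2$ is the standard invariant of a subfactor of $R$ if and only if $\delta_1^2$ and $\delta_2^2$ belong to $\mathcal C(R)$.
\end{theo}

\begin{proof}
A subfactor with this invariant is irreducible and has an intermediate subfactor, with indices $\delta_1^2$ and $\delta_2^2$ (\cite{bj}). This proves one implication.

Conversely, theorem 6 gives minimal bimodules $V,W$ over $R$ of dimensions $\delta_1,\delta_2$. By a theorem of Vaes (\cite{va}, theorem 5.1; see also Popa \cite{p95}), two countable fusion algebras of finite index $R$-bimodules become free after one of them is conjugated by a suitable automorphism. So we may assume that the nonempty alternating products of bimodules $V_m,W_n$ with $m,n\geq1$ are irreducible and nontrivial. The central vectors of $(VWWV)^n$ are then spanned by the noncrossing pairings in two colors. Thus $R\subset End((VW)_R)$ has the required invariant.
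\end{proof}

There remain the numbers $\delta^2\in(4,2+\sqrt5)$ outside $\mathbb E^2$. For each of them, theorem 6 shows that exactly one of two things happens. Either there is an irreducible hyperfinite subfactor of index $\delta^2$, contrary to Popa's conjecture, or the operators $c_i\otimes c_j+c_i^*\otimes c_j^*$ generate an algebra which is not Connes embeddable. We do not know which.

\end{document}
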